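\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ol}{\mathfrak{o}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\sln}{\mathfrak{sl}_n}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PSL}{{\rm PSL}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\newenvironment{pr}{\noindent{\it Proof:}}{\hfill$\Box$\par\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}

\begin{document}
\title{L\"uck approximation modulo $p$ for $\SL_n$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
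\maketitle

\begin{abstract}
Let $\ol$ be a ring of $S$-integers in a global function field of
characteristic $p$ and let $n\geq 3$. We prove that the normalized mod
$p$ Betti numbers of any free $\SL_n(\ol)$-complex of finite type
converge along every residual chain, with a limit independent of the
chain. The same limit is attained along arbitrary subgroups of growing
finite index which meet the centre trivially. For any subgroup of
$\GL_n(\ol)$ we obtain convergence along all principal congruence
subgroups, with an explicit error term. We also treat cohomology with
coefficients in simple modular representations of growing dimension.
\end{abstract}

\section{Introduction}
\footnotetext[0]{2020 Mathematics Subject Classification: 20J05, 20G30
(primary), 20C33, 11F75 (secondary).

Keywords: L\"uck approximation, mod $p$ Betti numbers, congruence
subgroups.}
Let $\Gamma$ be a group and $X$ a free $\Gamma$-CW-complex of finite
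type, i.e. with finitely many orbits of cells in each dimension. A
residual chain is a descending sequence of normal subgroups
$\Delta_j\subseteq\Gamma$ of finite index with trivial intersection.
By a theorem of L\"uck the numbers
$b_i(\Delta_j\backslash X;\mathbb{Q})/[\Gamma:\Delta_j]$ converge, for
every such chain, to the $i$-th $L^2$-Betti number of $X$ (cf. [L1]).
The proof uses spectral measures and breaks down over $\F_p$. This
leaves a basic problem (cf. [Fa], [JZ] and [L2], Introduction and
\S2.2): do the numbers
\[b_i(\Delta_j\backslash X;\F_p)/[\Gamma:\Delta_j]\]
converge, and is the limit independent of the chain?

Both answers are positive for amenable groups ([LLS]). For other groups
the results in the literature restrict either the chain or the complex.
Thus, the limit exists along $p$-adic analytic towers ([CE] and [BLLS],
Thm. 1.4) and, by monotonicity, along chains of $p$-power index
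([BLLS], Thm. 1.6). For RFRS groups there is a result along suitably
cofinal chains ([Si], Appendix A). All chains are allowed for the
classifying spaces of right-angled Artin groups ([AOS]) and, in low
degrees, for those of various lattices of higher rank ([Fr], [ABFG]).

We solve the problem, for all chains, all complexes and all degrees,
for the groups $\Gamma=\SL_n(\ol)$ where $n\geq 3$ and $\ol$ is a ring
of $S$-integers in a global field of characteristic $p$. An example is
$\SL_3(\F_p[t])$. The subgroups need be neither normal nor nested: there
is a number $\beta_i(X)$ such that
\[\frac{b_i(\Delta\backslash X;\F_p)}{[\Gamma:\Delta]}\longrightarrow
\beta_i(X)\qquad\mbox{for }[\Gamma:\Delta]\rightarrow\infty\]
where $\Delta$ runs through {\it all} subgroups of finite index which
meet the finite centre of $\Gamma$ trivially (Thm. \ref{main}, Cor.
\ref{luck}). This is a mod $p$ counterpart, for the subgroups of a
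fixed lattice, of the convergence theorems for rational Betti numbers
in higher rank ([ABB], [GL]). We know of no earlier solution of the
problem for a non-amenable linear group.

The proof starts with principal congruence subgroups, and here $\Gamma$
may be any subgroup of $\GL_n(\ol)$. We show that the normalized Betti
number at level $\n$ exceeds its limit by
$O((\deg\n)^{-1/3}\log(2\deg\n))$ (Thm. \ref{principal}, Cor.
\ref{betti}). The main device is to replace a representation over $\ol$
by the tensor product of its $f$ conjugates over a rational subfield.
If the determinant is one, the poles of the factors largely cancel and
the height of the product is of order $\sqrt{f}$ rather than $f$. This
allows us to move the points at which the factors are specialized
(Prop. \ref{move}). Steinberg's theorems then relate the
specializations to regular representations of finite groups.

All our estimates are uniform under tensoring with an arbitrary
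representation. As a consequence, normalized cohomology with
coefficients in the simple modules $L(\lambda)$ of $\SL_n$ converges
for $\dim L(\lambda)\rightarrow\infty$ and fixed central character
(Cor. \ref{weight}). Over $\mathbb{C}$ a convergence of this type was
conjectured by Guerrero S\'anchez and Souza (cf. [GS]). Simple modules
also account for those subgroups $\Delta$ whose level involves a prime
of large degree. The remaining ones are handled by filtering induced
modules along the congruence filtration.

\medskip\noindent{\it Notations.} Let $F$ be a global function field
of characteristic $p$ with field of constants $\F_q$, let $S$ be a
nonempty finite set of places and $\ol$ the ring of functions regular
outside $S$. Ideals $\n\subseteq\ol$ are nonzero and proper, and
$\deg\n:=\dim_{\F_q}\ol/\n$. A prime $v$ of $\ol$ has completion
$\ol_v$ and residue field $\kappa_v\subseteq\ol_v$. We fix an
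algebraically closed field $k\supseteq\F_q$ and write $\F$ for the
algebraic closure of $\F_q$ in $k$. Let $C$ be the smooth connected
curve ${\rm Spec}(\ol\otimes_{\F_q}k)$, let $\bar C$ be its smooth
completion and $\Sigma:=\bar C\setminus C$. The $q$-Frobenius on $\F$
resp. on $C(\F):={\rm Hom}_{\F_q}(\ol,\F)$ is denoted by $\varphi$.
Unless stated otherwise a module for a group is a nonzero finite
dimensional representation over $k$.

\section{Ranks and heights}

In this section we express Betti numbers through ranks and bound the
loss of rank under specialization along a curve.

Let $\Gamma$ be any group and fix a matrix
$A=\sum_{\gamma\in\Xi}A_\gamma\gamma$ of size $a\times a$ over
$k[\Gamma]$, with $\Xi\subseteq\Gamma$ finite. For a $\Gamma$-module
$M$ put
\[\rk(M):=\rk_A(M):=\frac{\dim A(M^a)}{\dim M}\in[0,a].\]
On a direct sum $\rk$ is the average of its values on the summands,
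weighted by dimension. If $M$ carries a filtration by submodules then
$A$ acts by a block triangular matrix whence
\begin{equation}\label{filt}\rk(M)\geq\rk(\gr M).\end{equation}
If $Q$ is a finite quotient of $\Gamma$ and $N$ a $Q$-module then
$k[Q]\otimes N$ is free over $k[Q]$. Hence, for every $\Gamma$-module
$\sigma$,
\begin{equation}\label{absorb}
\rk(\sigma\otimes k[Q]\otimes N)=\rk(\sigma\otimes k[Q]).
\end{equation}
Let $X$ be a free $\Gamma$-CW-complex of finite type with $c_i$ orbits
of $i$-cells and let $H^*_\Gamma(X,M)$ be the cohomology of
${\rm Hom}_\Gamma(C_*(X),M)$. The differentials are given by matrices
$A_i$ over $\mathbb{Z}[\Gamma]$, which we make square by adding zeros,
and
\begin{equation}\label{coh}
\frac{\dim H^i_\Gamma(X,M)}{\dim M}=c_i-\rk_{A_i}(M)-\rk_{A_{i+1}}(M).
\end{equation}
For $M=k[\Gamma/\Delta]$ the left-hand side equals
$b_i(\Delta\backslash X;\F_p)/[\Gamma:\Delta]$. It thus suffices to
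study $\rk$.

Let $Y$ be a smooth connected projective curve over $k$ and $B$ an
$N\times N$ matrix over $k(Y)$. For a closed point $y$ with uniformizer
$\pi$ put $L:=\mathcal{O}_{Y,y}^N$ and
\[h_y(B):={\rm length}\,((L+BL)/L),\qquad h(B):=\sum_yh_y(B).\]
Clearly $h_y(B+B')\leq h_y(B)+h_y(B')$ and
$h_y(B_0\otimes B)\leq N_0h_y(B)$ for a constant matrix $B_0$ of size
$N_0$. If the nonzero entries in the Smith form of $B$ at $y$ are
$\pi^{-a_1},\ldots,\pi^{-a_r}$ we call the $a_i$ the {\it exponents} of
$B$ at $y$. Then $h_y(B)=\sum_i\max(a_i,0)$, and this number bounds the
order of the pole at $y$ of any minor of $B$.

The first lemma is a function field form of the determinant estimate
underlying [L1].

\begin{lem}\label{height}
Let $B$ have rank $r$ and let $Z$ be an effective divisor avoiding the
poles of $B$. If $r_Z$ is the rank over $k$ of $B$ acting on
$\mathcal{O}_Z^N$ then $0\leq r\deg Z-r_Z\leq h(B)$.
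\end{lem}
\begin{pr}
Let $\mu$ be a nonzero minor of size $r$. Let $y$ have multiplicity
$n_y>0$ in $Z$ and let $-b_1,\ldots,-b_r$ be the exponents at $y$. Then
$b_i\geq0$ and $y$ contributes
$\sum_i\min(b_i,n_y)\leq\sum_ib_i\leq\ord_y\mu$ to $r\deg Z-r_Z$. But
$\mu$ has as many zeros as poles, hence at most $h(B)$.
\end{pr}

A homomorphism $E:\Gamma\rightarrow\GL_m(\ol)$ gives a $\Gamma$-module
$E_x$ for every $x\in C(k)$, by evaluation, and a $\Gamma$-module
$E_\m:=(\ol/\m)^m\otimes_{\F_q}k$ for every ideal $\m$. For a related
use of congruence quotients in characteristic zero cf. [BJ].

\begin{lem}\label{twist}
There is a constant $c=c(A,E)$ with the following property. If $\Gamma$
acts on $E_\n$ through a finite quotient $Q$ and $N$ is any of the
modules $E_x$, $E_\m$ then, for all $\sigma$,
\[\rk(\sigma\otimes k[Q]\otimes N)\leq\rk(\sigma\otimes k[Q])+c/\deg\n.\]
\end{lem}
\begin{pr}
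Put $\sigma':=\sigma\otimes k[Q]$ and
$B:=\sum_\gamma A_\gamma\otimes\sigma'(\gamma)\otimes E(\gamma)$, a
matrix over $k(\bar C)$ with
$h(B)\leq a\dim\sigma'\sum_{\gamma\in\Xi}h(E(\gamma))$. By Lem.
\ref{height} the rank of $B$ divided by $m\dim\sigma'$ is at least
$\rk(\sigma'\otimes N)$ and at most
$\rk(\sigma'\otimes E_\n)+c/\deg\n$. Now use (\ref{absorb}).
\end{pr}

We now {\bf fix} a homomorphism $V:\Gamma\rightarrow\SL_d(\ol)$ with
$d\geq2$. Constants implied by $O(.)$ depend on $\ol$, $V$ and $A$
only. In particular, they never depend on the auxiliary module $\sigma$.
For an effective divisor $D=\sum_xn_xx$ on $C$ put
\[V_D:=\bigotimes_xV_x^{\otimes n_x},\qquad\iota(D):=\prod_xn_x!\,.\]

\begin{prop}\label{move}
Let $D,D'$ be effective divisors on $C$ with $D-D'=\dv(u)$ where
$u\in k(C)$ is not a $p$-th power. Suppose that
$\ord_z(u-1)\geq e\geq1$ for all $z\in\Sigma$. Then, for all $\sigma$,
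\[\rk(\sigma\otimes V_D)\geq\rk(\sigma\otimes V_{D'})-O(\iota(D)\,e^{-1/2}).\]
\end{prop}
\begin{pr}
Absorbing the common part of $D$ and $D'$ into $\sigma$ we may assume
that they are the fibres over $0$ resp. $\infty$ of the separable
morphism $u:\bar C\rightarrow\PP^1$. Let $f$ be its degree, let
$\psi:Y\rightarrow\PP^1$ be its Galois closure, of degree $\nu$, and
let $\pi_1,\ldots,\pi_f:Y\rightarrow\bar C$ be the morphisms over
$\PP^1$. For each $y\in Y(k)$ we have the identity of divisors
$\sum_i\pi_i(y)=u^*(\psi(y))$. Put
\[W(\gamma):=\bigotimes_{i=1}^f\pi_i^*V(\gamma),\qquad
B:=\sum_{\gamma\in\Xi}A_\gamma\otimes\sigma(\gamma)\otimes W(\gamma).\]
At a point over $0$ resp. $\infty$ the matrix $B$ specializes to the
action of $A$ on $\sigma\otimes V_D$ resp. $\sigma\otimes V_{D'}$.

We estimate $h(B)$. Let $\gamma\in\Xi$. The exponents of $V(\gamma)$
vanish at the points of $C$. At $z\in\Sigma$ they are bounded in
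absolute value by a constant $c$, and their sum is zero since
$\det V(\gamma)=1$. Thus $W(\gamma)$ has poles only over $1\in\PP^1$.
Let $\psi(y)=1$, let $\epsilon_y$ be the ramification index of $\psi$ at
$y$ and put $e_z:=\ord_z(u-1)$. Exactly $e_z$ of the $\pi_i$ map $y$ to
$z$, each with ramification index $\epsilon_y/e_z$. The exponents of a
tensor product are obtained by choosing one exponent from each factor
and adding. Hence a uniformly chosen exponent $\xi$ of $W(\gamma)$ at
$y$ is a sum of independent random variables of mean zero, and
\[\mathbb{E}(\xi^2)\leq\sum_{z\in\Sigma}e_z(c\epsilon_y/e_z)^2
\leq c^2\epsilon_y^2|\Sigma|/e.\]
It follows that
$h_y(W(\gamma))=d^f\,\mathbb{E}(\max(\xi,0))\leq
d^fc\,\epsilon_y(|\Sigma|/e)^{1/2}$. Since $\sum_y\epsilon_y=\nu$ we
obtain
\[h(B)=O(\nu\,e^{-1/2}\,d^f\dim\sigma).\]
The stabilizer in $Gal(Y/\PP^1)$ of a point $y$ over $0$ permutes the
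$\pi_i$ faithfully and preserves the map $i\mapsto\pi_i(y)$. Its order
is therefore at most $\iota(D)$ whence there are at least
$\nu/\iota(D)$ points over $0$. Apply Lem. \ref{height} to their sum:
the rank of $B$ divided by $d^f\dim\sigma$ exceeds
$\rk(\sigma\otimes V_D)$ by at most $O(\iota(D)e^{-1/2})$. On the other
hand it is at least $\rk(\sigma\otimes V_{D'})$.
\end{pr}

\section{Almost free modules}

We next show that suitable modules $V_D$ are close to regular
representations. Let $H$ be a finite group. Call an $H$-module $M$
{\it $\eta$-free} if some multiple $M^{\oplus b}$ has a free direct
summand (possibly zero) of dimension at least $(1-\eta)b\dim M$. In this
case, for any homomorphism $\Gamma\rightarrow H$ and any $\sigma$,
\begin{equation}\label{free}
|\rk(\sigma\otimes M)-\rk(\sigma\otimes k[H])|\leq a\eta.
\end{equation}
The tensor product of an $\eta$-free module with any $H$-module is
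$\eta$-free. The external tensor product of $\eta_i$-free $H_i$-modules
is $(\sum_i\eta_i)$-free over $\prod_iH_i$. We write $\chi_M$ for the
Brauer character of $M$.

\begin{lem}\label{crit}
Suppose that $M$ has a projective summand of dimension at least
$(1-\eta)\dim M$ and that $|\chi_N(g)|\leq\eta'\dim N$ for all
$p$-regular $g\neq1$. Then $M\otimes N$ is $(\eta+|H|\eta')$-free.
\end{lem}
\begin{pr}
We may assume that $M$, and hence $P:=M\otimes N$, is projective. By the
orthogonality relations ([Se], 18.1) the projective cover of a simple
module $L$ occurs in $P$ with multiplicity
\[\frac1{|H|}\sum_{g\ p\mbox{\scriptsize-regular}}\chi_P(g^{-1})\chi_L(g)
\geq(1-|H|\eta')\frac{\dim P}{|H|}\dim L.\]
In $k[H]$ it occurs with multiplicity $\dim L$ whence the claim.
\end{pr}

The next lemma is a variant of a classical fact (cf. [BK]).

\begin{lem}\label{faithful}
If $N=k\oplus N'$ with $N'$ faithful then $N^{\otimes m}$ is
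$\eta_m$-free with $\eta_m\rightarrow0$.
\end{lem}
\begin{pr}
As $k$ is infinite some $w\in N'$ has trivial stabilizer. The vectors
$(1,gw)$, $g\in H$, are pairwise non-proportional, so their $|H|$-th
tensor powers are linearly independent. They span a free submodule of
$N^{\otimes|H|}$ which, being injective, splits off. Hence the relative
dimension of a maximal projective summand of $N^{\otimes m}$ tends to
$1$. Moreover $|\chi_N(g)|<\dim N$ for $p$-regular $g\neq1$. Apply Lem.
\ref{crit} to $N^{\otimes\lfloor m/2\rfloor}\otimes
N^{\otimes\lceil m/2\rceil}$.
\end{pr}

Let $L(\lambda)$ be the simple rational $\SL_d$-module of highest weight
$\lambda$. It is defined over $\F_p$. The weight $\lambda$ is called
{\it $q$-restricted} if its coordinates in the basis of fundamental
weights lie in $[0,q-1]$. If they all equal $q-1$ then $L(\lambda)$ is
the Steinberg module $St$. An upper index $(q^i)$ denotes Frobenius
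twist.

\begin{theo}{\bf (Steinberg)}\label{steinberg}
{\rm (i)} For $q$-restricted weights $\lambda_0,\ldots,\lambda_{r-1}$
one has $L(\sum_iq^i\lambda_i)=\bigotimes_iL(\lambda_i)^{(q^i)}$. These
modules are precisely the simple $\SL_d(\F_{q^r})$-modules.

{\rm (ii)} The module $St$ is a Weyl module, and
$\bigotimes_{i=0}^{r-1}St^{(q^i)}$ is projective over
$\SL_d(\F_{q^r})$.
\end{theo}
See [St], or [Jan], II.3.17/18 together with [H], Chapters 2 and 9. Let
$U=k^d$ be the standard module and let $\PSL_d(\F_{q^r})$ be the
quotient of $\SL_d(\F_{q^r})$ by its scalars.

\begin{prop}\label{power}
There are $\theta<1$ and a multiple $m_0$ of $d$, depending only on $d$
and $q$, such that for all $r\geq1$ and all positive multiples $m$ of
$m_0$ the $\PSL_d(\F_{q^r})$-module
$\bigotimes_{i=0}^{r-1}(U^{(q^i)})^{\otimes m}$ is
$2q^{d^2r}\theta^m$-free.
\end{prop}
\begin{pr}
The highest weight of $St$ is the partition
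$\lambda=((d-1)(q-1),\ldots,q-1)$, of size $n_0$ say. We recall why
$St$ is a summand of $U^{\otimes n_0}$. The Specht module of $\lambda$
lies in the $\lambda$-weight space of $U^{\otimes n_0}$ and consists of
highest weight vectors. The parts of $\lambda$ are distinct, so the
standard bilinear form does not vanish on it ([Jam], Thm. 11.1). Choose
$w,w'$ in it with $\langle w,w'\rangle\neq0$. The submodules $W,W'$
which they generate are quotients of the Weyl module and so isomorphic
to $St$. Now $W'^\perp$ is a submodule of codimension $\dim St$ not
containing $W$ whence $U^{\otimes n_0}=W\oplus W'^\perp$.

Put $m_0:=2dn_0$ and write our module as $M\otimes M$ with
$M:=\bigotimes_i(U^{(q^i)})^{\otimes m/2}$. By the first step
$U^{\otimes m/2}$ is the direct sum of a module having $St$ as a tensor
factor and of a module of relative dimension at most $\theta^m$, for
some $\theta<1$. By Thm. \ref{steinberg} $M$ has a summand of relative
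dimension at least $1-r\theta^m$ which is projective over
$\SL_d(\F_{q^r})$ and hence over $\PSL_d(\F_{q^r})$.

A nontrivial $p$-regular element of $\PSL_d(\F_{q^r})$ lifts to a
semisimple matrix $g$ having two distinct eigenvalues. Let
$\exp(2\pi\sqrt{-1}\,\alpha)$, $0<\alpha\leq1/2$, be a ratio of their
Brauer lifts. The least $i\geq0$ with $q^i\alpha\geq1/(2q)$ satisfies
$q^i\alpha\leq1/2$. Thus the Brauer character of $U^{(q^i)}$ at $g$ has
absolute value at most $d-2+2\cos(\pi/2q)<d$. Since it depends only on
$i$ modulo $r$ we get $|\chi_M(g)|\leq\theta^m\dim M$ after increasing
$\theta<1$. Now apply Lem. \ref{crit}.
\end{pr}

Let $Q_\n$ be the image of $\Gamma$ under $V$ in $\SL_d(\ol/\n)$ modulo
scalars. If $D\neq0$ is a $\varphi$-invariant effective divisor
supported in $C(\F)$ let $\dd(D)$ be the product of the primes of $\ol$
lying under $D$.

\begin{cor}\label{regular}
If all primes under $D$ have degree at most $r$ and $m_0|m$ then
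$V_{mD}$ is a $Q_{\dd(D)}$-module and, for all $\sigma$,
\[|\rk(\sigma\otimes V_{mD})-\rk(\sigma\otimes k[Q_{\dd(D)}])|
\leq2a\deg(D)\,q^{d^2r}\theta^m.\]
\end{cor}
\begin{pr}
The points over a prime $v$ form one $\varphi$-orbit, of length
$\deg v$. By the proposition $V_{mD}$ is therefore pulled back from a
$2\deg(D)q^{d^2r}\theta^m$-free module for
$H:=\prod_{v|\dd(D)}\PSL_d(\kappa_v)$. The restriction of $k[H]$ to the
subgroup $Q_{\dd(D)}$ is free, so (\ref{free}) applies.
\end{pr}

\section{Principal congruence subgroups}

We construct the limit along one special sequence of levels and
afterwards compare an arbitrary level with it.

Choose $t\in\ol$ which has a pole at every place of $S$ and is not a
$p$-th power. Put $g_0:=t$ and $g_{r+1}:=g_r^q-g_r$. For $b\in k$ let
$D_r(b)$ be the divisor of zeros of $g_r-b$, and for $s\geq1$ put
\[D_r:=D_r(0),\qquad D_r^s:=\sum_{b\in\F_{q^s}}D_r(b).\]
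Note that $D_r^1=D_{r+1}$. As a polynomial in $t$ the function $g_r$ has
degree $q^r$ and derivative $\pm1$. Hence $g_r$ and $t$ have the same
ramification indices on $C$, and $\iota$ is bounded, independently of
$r$, on all sums of distinct fibres $D_r(b)$. Applying Prop. \ref{move}
to $u=(g_r-b)/(g_r-b')$ and to its inverse, with $e=q^r$, yields
\begin{equation}\label{fibres}
\rk(\sigma\otimes V_{D_r(b)})=\rk(\sigma\otimes V_{D_r(b')})+O(q^{-r/2})
\end{equation}
for all $b,b'\in k$ and all $\sigma$. Abbreviate
\[R_r(\sigma):=\rk(\sigma\otimes k[Q_{\dd(D_r)}]),\qquad
R_r^s(\sigma):=\rk(\sigma\otimes k[Q_{\dd(D_r^s)}]).\]

\begin{lem}\label{limit}
The limit $\Phi(\sigma):=\lim_rR_r(\sigma)$ exists and equals
$\lim_rR_r^s(\sigma)$ for each $s$. There is a multiple $m_1$ of $m_0$
such that, for $r\geq1$ and every positive multiple $m$ of $m_1r$,
\begin{equation}\label{approx}
\rk(\sigma\otimes V_{mD_r})=\Phi(\sigma)+O(rq^{-r/2}).
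\end{equation}
\end{lem}
\begin{pr}
If $x$ lies in the support of $D_r^s$ then $t(x)$ is killed by the
additive operator $(\varphi^s-1)(\varphi-1)^r$. This operator divides
$(\varphi^s-1)^{p^j}=\varphi^{sp^j}-1$ as soon as $p^j>r$. Thus the
primes under $D_r^s$, and in particular those under $D_r$, have degree
$O(sr)$. Also $\deg D_r^s=O(q^{r+s})$. For a suitable $m_1$ the bound in
Cor. \ref{regular} for these two divisors is therefore at most $q^{-r}$
whenever $m\geq m_1sr$. Take $m=m_1sr$ and use (\ref{fibres}) $q^sm$
times to pass from $mD_r^s$ to $q^smD_r$. We obtain
\[R_r^s(\sigma)=R_r(\sigma)+O(sq^s\,rq^{-r/2}).\]
For $s=1$ this shows that $R_r(\sigma)$ converges, with error
$O(rq^{-r/2})$. The remaining statements follow.
\end{pr}

Being a limit of the $R_r$ the function $\Phi$ is a weighted average on
direct sums and satisfies (\ref{filt}) and (\ref{free}).

\begin{lem}\label{invariant}
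For every $\n$ and every $Q_\n$-module $N$ one has
$\Phi(\sigma\otimes N)=\Phi(\sigma)$.
\end{lem}
\begin{pr}
If $\n$ is squarefree let $s$ be divisible by the degrees of its prime
factors. Then $\n$ divides $\dd(D_r^s)$ for all $r$ and the claim
follows from (\ref{absorb}). In general let $\n'$ be the radical of
$\n$. The kernel of $Q_\n\rightarrow Q_{\n'}$ is a $p$-group, so $N$ has
a filtration for which $\gr N$ is a $Q_{\n'}$-module. Hence
$\Phi(\sigma\otimes N)\geq\Phi(\sigma)$.

Put $E:=1\oplus{\rm End}(V)$. Then $E_\n$ is a faithful $Q_\n$-module
with a trivial summand. Apply Lem. \ref{twist} at the levels $\dd(D_r)$,
which have degree at least $q^r$. In the limit we obtain
$\Phi(\sigma\otimes E_\n)\leq\Phi(\sigma)$ for all $\sigma$. Iterating
and using Lem. \ref{faithful} gives
$\Phi(\sigma\otimes k[Q_\n])\leq\Phi(\sigma)$, and equality holds by the
first step. Applying this equality to $\sigma\otimes N$ and to $\sigma$
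we conclude by (\ref{absorb}).
\end{pr}

\begin{theo}\label{principal}
For all ideals $\n$ and all $\Gamma$-modules $\sigma$,
\[0\leq\Phi(\sigma)-\rk(\sigma\otimes k[Q_\n])
=O((\deg\n)^{-1/3}\log(2\deg\n)).\]
\end{theo}
\begin{pr}
Put $\sigma':=\sigma\otimes k[Q_\n]$, so that
$\Phi(\sigma')=\Phi(\sigma)$. Let $r\geq1$, $m:=m_1r$ and
$E:=V^{\otimes d}$. The group $\Gamma$ acts on $E_\n$ through $Q_\n$,
and $V_{mD_r}$ is a tensor product of $O(rq^r)$ modules $E_x$. Removing
these one at a time by Lem. \ref{twist} and using (\ref{approx}) we get
\[\Phi(\sigma')\leq\rk(\sigma')+O(rq^r/\deg\n)+O(rq^{-r/2}).\]
The least $r\geq1$ with $q^r\geq(\deg\n)^{2/3}$ gives the stated error.

It remains to see that $\Phi(\sigma')\geq\rk(\sigma')$. Let $x\in C(\F)$
lie over a prime factor of $\n$ and let $l:=\deg D_0$. The divisor
$D_0-lx$ has degree zero and is defined over a finite field. Hence there
are a positive multiple $N$ of $d$ and a function $u_0$ with
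$\dv(u_0)=N(D_0-lx)$ and $u_0=1$ on $\Sigma$. Choose distinct
$b_1,\ldots,b_N\in k$ and put
\[D:=\sum_iD_r(b_i),\qquad
u:=u_0^{q^r}\prod_i\frac{g_r-b_i}{t^{q^r}}.\]
Then $du\neq0$ and $\dv(u)=D-q^rNlx$. Since $g_r-t^{q^r}$ has degree at
most $q^{r-1}$ in $t$ we have $\ord_z(u-1)\geq q^r-q^{r-1}$ on $\Sigma$.
Let $r\rightarrow\infty$ with $N$ fixed. By (\ref{approx}),
(\ref{fibres}) and $m$ applications of Prop. \ref{move},
\begin{align*}
\Phi(\sigma')&=\rk(\sigma'\otimes V_{mND_r})+o(1)
=\rk(\sigma'\otimes V_{mD})+o(1)\\
&\geq\rk(\sigma'\otimes V_x^{\otimes mq^rNl})+o(1).
\end{align*}
The last rank equals $\rk(\sigma')$ by (\ref{absorb}).
\end{pr}

\begin{cor}\label{betti}
Let $\Gamma\subseteq\GL_n(\ol)$ be any subgroup, $n\geq1$, and let
$\Gamma(\n)$ be the kernel of $\Gamma\rightarrow\GL_n(\ol/\n)$. For
every free $\Gamma$-CW-complex $X$ of finite type and every $i$ there
are $\beta_i(X)$ and $c$ such that, for all $\n$,
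\[0\leq\frac{b_i(\Gamma(\n)\backslash X;\F_p)}{[\Gamma:\Gamma(\n)]}-\beta_i(X)
\leq c\,(\deg\n)^{-1/3}\log(2\deg\n).\]
\end{cor}
\begin{pr}
For $V(\gamma):={\rm diag}(\gamma,\det\gamma^{-1},1)$ one has
$Q_\n=\Gamma/\Gamma(\n)$. Use (\ref{coh}).
\end{pr}

We call $\delta(M):=\Phi(M)-\rk(M)$ the {\it defect} of $M$. From now on
it will suffice to bound defects from above, for the following reason.
Fix a prime $v_0$ and put $c_0:=|Q_{v_0}|$.

\begin{lem}\label{twosided}
Let $\eps\geq0$. If $\delta(M\otimes L)\leq\eps$ for all simple
$Q_{v_0}$-modules $L$ then $|\delta(M)|\leq c_0\eps$.
\end{lem}
\begin{pr}
A composition series of $k[Q_{v_0}]$ has a trivial factor, and
$\Phi(M\otimes L)=\Phi(M)$ for all factors $L$. By the theorem and
(\ref{filt}) we get
$0\leq\Phi(M)-\rk(M\otimes k[Q_{v_0}])\leq\delta(M)/c_0+\eps$.
\end{pr}

\section{Simple modules}

In this section we prove that a tensor product over many distinct points
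has small defect. We then apply this to the simple modules of
$\SL_n(\ol)$.

\begin{prop}\label{constant}
The number $\Phi(\sigma\otimes V_x)$ does not depend on $x\in C(\F)$.
\end{prop}
\begin{pr}
Let $\mathcal{P}$ be the set of pairs $(x,\varphi^jx)$ where $x\in C(\F)$
and $q^j\equiv1$ modulo the prime-to-$p$ part of $d$. It is Zariski dense
in $C\times C$ since its closure contains infinitely many irreducible
curves. If $(x,y)\in\mathcal{P}$ lies over the prime $v$ then the
scalars of $\SL_d(\kappa_v)$ act trivially on $V_x^*\otimes V_y$ whence
$\Phi(\sigma\otimes V_x^*\otimes V_y)=\Phi(\sigma)$ by Lem.
\ref{invariant}.

For fixed $\n$ the function
$(x,y)\mapsto\rk(\sigma\otimes V_x^*\otimes V_y\otimes k[Q_\n])$ attains
its maximum on a nonempty open set, hence at a point of $\mathcal{P}$.
By Thm. \ref{principal} this maximum is at most $\Phi(\sigma)$. Letting
$\deg\n\rightarrow\infty$ we find
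$\Phi(\sigma\otimes V_x^*\otimes V_y)\leq\Phi(\sigma)$ for all $x,y$ and
all $\sigma$. Therefore, for $x,y\in C(\F)$,
\[\Phi(\sigma\otimes V_y)=\Phi(\sigma\otimes V_x\otimes V_x^*\otimes V_y)
\leq\Phi(\sigma\otimes V_x),\]
and the claim follows by symmetry.
\end{pr}

\begin{theo}\label{distinct}
For every $\eps>0$ there is $f$ such that
$|\delta(\sigma\otimes V_D)|\leq\eps$ for all $\sigma$ and all sums $D$
of at least $f$ distinct points of $C(\F)$.
\end{theo}
\begin{pr}
Fix large integers $r,e$ and put $P:=m_1rD_r$. Let $g$ be the genus of
$\bar C$ and suppose $\deg D-\deg P-e|\Sigma|>2g-2$. By Riemann--Roch
over $\F$ there is a function $w$, defined over $\F$, with
$\ord_z(w-1)\geq e$ on $\Sigma$ and
\[D+\dv(w)=P+P'\]
for an effective divisor $P'$ supported in $C(\F)$. Either $w=1$, or $w$
has a simple pole and Prop. \ref{move} applies to $u=1/w$. In both cases
(\ref{approx}) gives
\begin{align*}
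\rk(\sigma\otimes V_D)&\geq\rk(\sigma\otimes V_{P'}\otimes V_P)-O(e^{-1/2})\\
&\geq\Phi(\sigma\otimes V_{P'})-O(rq^{-r/2}+e^{-1/2}).
\end{align*}
But $\Phi(\sigma\otimes V_{P'})=\Phi(\sigma\otimes V_{P+P'})
=\Phi(\sigma\otimes V_D)$ by Lem. \ref{invariant} resp. Prop.
\ref{constant}. This bounds the defect from above for all $\sigma$, and
Lem. \ref{twosided} finishes the proof.
\end{pr}

For the remainder of the paper we {\bf assume} $\Gamma=\SL_n(\ol)$ with
$n\geq2$. It is dense in $G:=\prod_vG_v$ where $G_v:=\SL_n(\ol_v)$.
Modules for $G$ and its closed subgroups are understood to have open
kernel. The centre $Z=\prod_v\mu_n(\kappa_v)$ of $G$ has exponent prime
to $p$, and $Z_0:=\mu_n(\F_q)$ is the centre of $\Gamma$. We may take
for $V$ any $L(\lambda)$ with $\lambda\neq0$. Unless indicated otherwise
we take the standard representation.

\begin{lem}\label{centre}
{\rm (i)} The function $\Phi$ is the same for all $V=L(\lambda)$,
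$\lambda\neq0$.

{\rm (ii)} If $Z_0$ acts on a $G$-module $M$ through a character
$\omega$ then $\Phi_\omega:=\Phi(M)$ depends only on $\omega$.
\end{lem}
\begin{pr}
(i) Over an algebraically closed field the elements of $\SL_n$ acting by
scalars on $L(\lambda)$ form a proper normal subgroup containing the
centre, hence equal to it. So the kernels of the maps
$G\rightarrow Q_\n$ have intersection $Z$. By compactness every
$G/Z$-module is a $Q_\n$-module for some $\n$. Let $\Phi',Q'_\m$ belong
to a second weight. By Thm. \ref{principal} and Lem. \ref{invariant} the
number $\rk(\sigma\otimes k[Q_\n]\otimes k[Q'_\m])$ tends to
$\Phi(\sigma)$ as well as to $\Phi'(\sigma)$ when both degrees tend to
infinity.

(ii) We may assume that $Z$ acts on $M$ through a character $\chi$. If
$M'$ has the same character then $M^*\otimes M'$ and $M\otimes M^*$ are
$G/Z$-modules whence $\Phi(M)=\Phi(M\otimes M^*\otimes M')=\Phi(M')$.
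Write $\Phi(\chi)$ for this number. It is defined for every character of
$Z$ with open kernel, as one sees by induction of modules. Let $\chi_x$
be the central character of $V_x$. By Prop. \ref{constant} $\Phi(\chi)$
is invariant under the group generated by the $\chi_x\chi_y^{-1}$,
$x,y\in C(\F)$. If all these characters kill $z\in Z$ then
$\zeta:=\chi_x(z)$ is independent of $x$. Taking $y=\varphi x$ shows
$\zeta\in\F_q$ whence $z=\zeta\in Z_0$. By Pontryagin duality our group
consists of all characters of $Z/Z_0$.
\end{pr}

In particular $\Phi(M)=\Phi(\gr M)$ for every filtered $G$-module $M$,
so that
\begin{equation}\label{subadd}\delta(M)\leq\delta(\gr M).\end{equation}

\begin{cor}\label{simple}
For every $\eps>0$ there is $j$ with the following property. If
$L=\bigotimes_xL(\lambda_x)_x$ is a finite tensor product over at least
$j$ distinct points $x\in C(\F)$, with all $\lambda_x$ nonzero and
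$q$-restricted, then $|\delta(\sigma\otimes L)|\leq\eps$ for all
$\sigma$.
\end{cor}
\begin{pr}
There are only finitely many $q$-restricted weights. If $j$ is large
then one of them, say $\lambda$, occurs at enough points to apply Thm.
\ref{distinct} with $V=L(\lambda)$.
\end{pr}

\begin{cor}\label{weight}
Let $X$ be a free $\Gamma$-CW-complex of finite type and $\omega$ a
character of $Z_0$. Let $L$ run through the simple $G$-modules and the
representations $L(\lambda)$ over $F$ on which $Z_0$ acts by $\omega$.
Then $\dim H^i_\Gamma(X,L)/\dim L$ converges for
$\dim L\rightarrow\infty$.
\end{cor}
\begin{pr}
The kernels of the maps $G_v\rightarrow\SL_n(\kappa_v)$ are pro-$p$ and
act trivially on a simple $G$-module. By Thm. \ref{steinberg} such a
module has the form considered in Cor. \ref{simple}, and the number of
factors tends to infinity with the dimension. A matrix over
$\mathbb{Z}[\Gamma]$ has the same rank on $L(\lambda)$ over $F$ as on
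$L(\lambda)_x$ for almost all $x\in C(\F)$. If $x$ has large degree then
$L(\lambda)_x=\bigotimes_iL(\lambda_i)_{\varphi^ix}$ is of the same
form. In both cases the normalized rank tends to $\Phi_\omega$, and we
conclude by (\ref{coh}).
\end{pr}

\section{Subgroups of finite index}

We {\bf assume} in this section that $n\geq3$.

\begin{theo}{\bf (Bass-Milnor-Serre)}\label{csp}
The group $G$ is the profinite completion of $\Gamma$.
\end{theo}
This is the function field case of the congruence subgroup theorem of
[BMS]. We are thus led to modules induced from open subgroups
$H\subseteq G$. Put
\[\delta(H):=\sup_\tau\,\delta(\Ind_H^G\tau)\]
where $\tau$ runs through the $H$-modules. By (\ref{subadd}) simple
$\tau$ suffice. The choice $\tau=k[Q_{v_0}]$ shows $\delta(H)\geq0$, and
induction in stages shows $\delta(H')\leq\delta(H)$ for $H'\subseteq H$.
For a closed subgroup $H$ we let $\delta(H)$ be the infimum of $\delta$
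over the open subgroups containing it. Our aim is to prove that
$\delta(H)\rightarrow0$ for $H$ open and $[G:H]\rightarrow\infty$.

We begin with primes of large degree. Let $T_v\subseteq G_v$ be the
group of matrices ${\rm diag}(\alpha,1,\alpha^{-1},1,\ldots,1)$ with
$\alpha\in\kappa_v^\times$.

\begin{lem}\label{orbits}
If $G_v$ acts continuously and without fixed points on a finite set
$\Omega$ then $T_v$ has at most $(n^2+3)|\Omega|/|\kappa_v|$ orbits on
$\Omega$.
\end{lem}
\begin{pr}
Put $N:=|\kappa_v|$ and let $\pi$ be a nontrivial irreducible complex
representation of a finite quotient of $G_v$. Let
$U_{ij}\simeq\ol_v$ be the root subgroups. They are conjugate and
generate $G_v$. Suppose two of them, $U$ and $U'$, share their first or
their second index. Then $UU'\simeq\ol_v^2$ is normalized by a copy of
$\SL_2(\kappa_v)$, under which $U$ has $N+1$ conjugates, $U'$ among
them. Any two of these generate $UU'$, so a nontrivial character of
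$UU'$ is trivial on at most one of them. It follows that
$\pi^U\cap\pi^{U'}$ has codimension at most $\dim\pi/(N+1)$ in $\pi^U$.
As $n\geq3$, sharing an index in this way defines a connected graph on
the set of root subgroups. Intersecting along a spanning tree and using
$\pi^{G_v}=0$ we find $\dim\pi^{U_{12}}\leq n^2\dim\pi/(N+1)$.

The group $T_v$ permutes the nontrivial characters of $U_{12}$ freely.
Hence $\dim\pi\geq N-1$ and
\[\dim\pi^{T_v}\leq\Big(\frac{n^2}{N+1}+\frac1{N-1}\Big)\dim\pi.\]
In particular each $G_v$-orbit in $\Omega$ has at least $N$ elements, so
that $\dim\mathbb{C}[\Omega]^{G_v}\leq|\Omega|/N$. Summing over the
constituents of $\mathbb{C}[\Omega]$ bounds
$\dim\mathbb{C}[\Omega]^{T_v}$ as claimed.
\end{pr}

\begin{prop}\label{tame}
For every $\eps>0$ there is $r_0$ such that an open subgroup $H$ with
$\delta(H)>\eps$ contains $G_v$ for all $v$ with $\deg v\geq r_0$.
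\end{prop}
\begin{pr}
Suppose $G_v\not\subseteq H$ and let $M=\Ind_H^G\tau$. The normal
subgroup $G_v$ has no fixed point on $G/H$. By the lemma and Mackey's
formula each character of the $p'$-group $T_v$ occurs in $M$ with
multiplicity at most $(n^2+3)q^{-\deg v}\dim M$.

A composition factor of $M$ has the form
$\sigma\otimes\bigotimes_{x|v}L(\lambda_x)_x$ with $q$-restricted
$\lambda_x$ and $G_v$ acting trivially on $\sigma$. Let $j$ belong to
$\eps/2$ as in Cor. \ref{simple}, and call the factor small if fewer
than $j$ of the $\lambda_x$ are nonzero. At most $(c\deg v)^j$
characters of $T_v$ occur in small factors, where $c$ depends only on
$n$ and $q$. The other factors have defect at most $\eps/2$. Hence
(\ref{subadd}) gives
\[\delta(M)\leq\eps/2+a(n^2+3)(c\deg v)^jq^{-\deg v},\]
which is at most $\eps$ for large $\deg v$.
\end{pr}

We turn to the finitely many remaining primes. Let $\mathcal{W}$ be a
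nonempty finite set of primes, put $R:=\prod_{v\in\mathcal{W}}\ol_v$ and
let $\varpi$ generate the Jacobson radical of $R$. Write $G=K\times G'$
with $K:=\SL_n(R)$ and $G':=\prod_{v\notin\mathcal{W}}G_v$. For
$j\geq1$ let $K_j$ be the kernel of $K\rightarrow\SL_n(R/\varpi^j)$, a
normal pro-$p$ subgroup of $G$. If $j\geq b\geq1$ then
$1+\varpi^jX\mapsto X$ identifies $K_j/K_{j+b}$ with
$\sln(R/\varpi^b)$.

Let $H\supseteq G'$ be a closed subgroup of $G$. The groups $HK_j$ are
open and $\delta(H)=\lim_j\delta(HK_j)$. For $j\geq b$ conjugation gives
an action of $HK_b/K_b$ on the $\F_p$-vector space
\[E_j^b(H):=K_j/(H\cap K_j)K_{j+b}.\]

\begin{lem}\label{shrink}
Suppose that, for some $b$, the group $H$ acts nontrivially on
$E_j^b(H)$ for infinitely many $j$. Then $H$ has a proper closed
subgroup $H_1\supseteq G'$ with $\delta(H_1)=\delta(H)$.
\end{lem}
\begin{pr}
The spaces $E_j:=E_j^b(H)$ are quotients of the finite module
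$\sln(R/\varpi^b)$. Hence there is a module $E$, with nontrivial action,
such that $E_j\simeq E$ for infinitely many $j$ in a single residue
class modulo $b$. All indices $i,j,l\geq b$ below are taken from this
class. Let $H^*\subseteq HK_b$ be the kernel of the action on $E$. It
contains $K_b$ and $G'$. Put $B:=HK_b/H^*$ and $H_1:=H\cap H^*$.

We have $HK_l/HK_{l+b}=E_l$, with $H$ acting by conjugation and $K_l$ by
translation. Filter the group algebra $k[E_l]$ by the powers of its
augmentation ideal. Translations act trivially on $N_l:=\gr k[E_l]$, so
this is a module for $HK_b/K_b$. Thus for any $HK_b/K_b$-module $\tau$
the module $\Ind_{HK_{l+b}}^{HK_l}\tau=\tau\otimes k[E_l]$ has a
filtration with associated graded module $\tau\otimes N_l$.

Now let $i<j$ and let $\tau$ be a simple $HK_j$-module. The normal
pro-$p$ subgroup $HK_j\cap K_b$ acts trivially whence $\tau$ may be
viewed as an $HK_b/K_b$-module. Inducing in stages we obtain a
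filtration of $\Ind_{HK_j}^{HK_i}\tau$ with associated graded module
\[\tau\otimes N_{j-b}\otimes N_{j-2b}\otimes\cdots\otimes N_i
=\tau'\otimes N^{\otimes m},\qquad N:=\gr k[E],\]
where $m\rightarrow\infty$ for $j\rightarrow\infty$. The pieces of $N$
in degrees $0$ and $1$ are $k$ and $E\otimes_{\F_p}k$. By Lem.
\ref{faithful} $N^{\otimes m}$ is $\eta_m$-free over $B$. Since
$H^*\cap HK_i=H_1K_i$ we have
$\tau'\otimes k[B]=\Ind_{H_1K_i}^{HK_i}\tau'$. Inducing to $G$ and using
(\ref{subadd}) therefore yields
\[\delta(HK_j)\leq\delta(H_1K_i)+a\eta_m.\]
Let first $j$ and then $i$ tend to infinity. We get
$\delta(H)\leq\delta(H_1)$, and the reverse inequality is automatic.
\end{pr}

\begin{lem}\label{alternative}
Suppose that, for every $b$, the group $H$ acts trivially on $E_j^b(H)$
for all large $j$. Then $H$ is open, or its image in $G_v$ is central
for some $v\in\mathcal{W}$.
\end{lem}
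\begin{pr}
Consider the $R$-submodule
$\mathfrak{a}:=\sum_{h\in H}({\rm Ad}(h)-1)\sln(R)$ of $\sln(R)$. The
hypothesis says that for $X\in\mathfrak{a}$, every $b$ and all large
$j\geq b$ there is $h\in H\cap K_j$ with
\begin{equation}\label{lift}
h\equiv1+\varpi^jX\pmod{\varpi^{j+b}}.
\end{equation}
For $Y\in\sln(R)$ we then have
$\varpi^{-j}({\rm Ad}(h)-1)Y\equiv[X,Y]$ modulo $\varpi^b$. As $b$ is
arbitrary, $[X,Y]$ lies in the closed subspace $\mathfrak{a}[1/\varpi]$.
So each component $\mathfrak{a}_v[1/\varpi]$ is an ideal of $\sln(F_v)$,
where $F_v$ is the field of fractions of $\ol_v$.

An ideal containing a non-scalar matrix $X$ equals $\sln(F_v)$, in any
characteristic. Indeed, let $e_{ij}$ be the matrix units. If
$X_{ij}\neq0$ with $i\neq j$ choose a third index $l$ and note that
$[e_{jl},[e_{li},[e_{ji},X]]]=-X_{ij}e_{ji}$. If $X$ is diagonal use
$[X,e_{ij}]$. In either case the ideal contains an off-diagonal matrix
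unit, and each of these generates $\sln(F_v)$ as an ideal.

If some $\mathfrak{a}_v$ consists of scalars then, for $h\in H$ and
$i\neq j$, the nilpotent matrices $h_ve_{ij}h_v^{-1}$ and $e_{ij}$
differ by a scalar and so are equal. Thus $h_v$ is central. Otherwise
$\mathfrak{a}\supseteq\varpi^c\sln(R)$ for some $c$. Then (\ref{lift})
with $b=c+1$ shows $K_j\subseteq HK_{j+1}$ for all large $j$. Being
closed, $H$ contains some $K_j$ and is open.
\end{pr}

\begin{prop}\label{wild}
If a closed subgroup $H\supseteq G'$ is not open then $\delta(H)=0$.
\end{prop}
\begin{pr}
Consider the closed subgroups $G'\subseteq H'\subseteq H$ with
$\delta(H')=\delta(H)$. An open subgroup containing the intersection of
a chain of these contains, by compactness, a member of the chain. So the
intersection is again of this type and Zorn's lemma provides a minimal
one, $H_0$. By the two preceding lemmas $H_0$ has central image in some
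$G_v$. It therefore lies in the kernel $J$ of $G\rightarrow Q_{v^b}$ for
every $b$. For $M=\Ind_J^G\tau$ the module $M\otimes k[Q_{v^b}]$ is a
multiple of $M$. Hence Thm. \ref{principal} with $\sigma=M$ shows that
$\delta(J)\rightarrow0$ for $b\rightarrow\infty$.
\end{pr}

We can now prove the main result. Let $\Phi_{reg}$ be the mean of the
$\Phi_\omega$ over the characters $\omega$ of $Z_0$.

\begin{theo}\label{main}
Let $\Gamma=\SL_n(\ol)$, $n\geq3$, let $A$ be a matrix over $k[\Gamma]$
and $\eps>0$. For all subgroups $\Delta\subseteq\Gamma$ of sufficiently
large finite index and all $\Delta$-modules $\tau$ with finite image,
\[|\rk_A(\Ind_\Delta^\Gamma\tau)-\Phi(\Ind_\Delta^\Gamma\tau)|\leq\eps.\]
If $\Delta\cap Z_0=1$ then $\Phi(\Ind_\Delta^\Gamma\tau)=\Phi_{reg}$.
\end{theo}
\begin{pr}
If $\Delta\cap Z_0=1$ the induced module is free over $k[Z_0]$, so the
last statement follows from Lem. \ref{centre}. By Thm. \ref{csp}, Lem.
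\ref{twosided} and the projection formula it remains to show that
$\delta(H)\rightarrow0$ for open subgroups of growing index. Suppose on
the contrary that $\delta(H_i)>\eps$ with $[G:H_i]\rightarrow\infty$. By
Prop. \ref{tame} we may choose $\mathcal{W}$ such that all $H_i$ contain
$G'$. The groups $K/K_j$ are finite. After passing to a subsequence
$H_iK_j$ is therefore, for each $j$, equal to a fixed group $H^{(j)}$
for large $i$. Put $H:=\bigcap_jH^{(j)}$. Since $H^{(j+1)}K_j=H^{(j)}$,
compactness gives $HK_j=H^{(j)}$. Thus
$\delta(H)=\lim_j\delta(H^{(j)})\geq\eps$, and by Prop. \ref{wild} $H$
contains some $K_l$.

For large $i$ we now have $K_l\subseteq H_iK_{2l}$, that is
$(H_i\cap K_l)K_{2l}=K_l$. The Lie algebra $\sln(R/\varpi)$ is perfect
and its bracket describes the commutator maps
$K_l/K_{l+1}\times K_j/K_{j+1}\rightarrow K_{l+j}/K_{l+j+1}$. Hence
$K_{2l}$ lies in the closed commutator subgroup, and so in the Frattini
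subgroup, of the pro-$p$ group $K_l$. It follows that
$H_i\supseteq K_lG'$ for large $i$, which contradicts
$[G:H_i]\rightarrow\infty$.
\end{pr}

\begin{cor}\label{luck}
Let $X$ be a free $\SL_n(\ol)$-CW-complex of finite type, $n\geq3$. Let
$\Delta_j$ be subgroups of finite index with $\Delta_j\cap Z_0=1$ and
$[\Gamma:\Delta_j]\rightarrow\infty$. Then, for all $i$,
\[\lim_{j\rightarrow\infty}
\frac{b_i(\Delta_j\backslash X;\F_p)}{[\Gamma:\Delta_j]}=\beta_i(X).\]
In particular, the limit exists along every residual chain and does not
depend on the chain.
\end{cor}
\begin{pr}
Take $\tau=k$ in the theorem and use (\ref{coh}). The groups
$\Gamma(\n)$ meet $Z_0$ trivially, which identifies the limit with the
number $\beta_i(X)$ of Cor. \ref{betti}. Since $Z_0$ is finite, almost
all members of a residual chain meet it trivially as well.
\end{pr}

Remarks:

1. By Cor. \ref{betti} the number $\beta_i(X)$ is the infimum of the
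normalized Betti numbers over all principal congruence subgroups. We
have no closed formula for it, and we do not claim that it equals the
$L^2$-Betti number, which it bounds from above.

2. The exponent $1/3$ in Cor. \ref{betti} cannot be raised beyond $1$.
Indeed, let $\Gamma$ be generated by the unit $1+t$ of
$\F_p[t,(1+t)^{-1}]$ and let $X=\mathbb{R}$. For $\n=(t^{p^j})$ the
normalized zeroth Betti number equals $1/\deg\n$.

3. The method needs the coefficients to have the characteristic of $F$,
and Prop. \ref{move} needs $F$ to have transcendence degree one. We
leave open the case of coefficients $\F_\ell$ with $\ell\neq p$, as well
as that of the groups $\SL_n(\mathbb{Z})$ and $\SL_n(\F_p[t_1,t_2])$.

\end{document}
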